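\documentclass[11pt]{amsart}
\usepackage{amssymb}
\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\norm}[1]{\left\Vert #1\right\Vert}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{problem}{Problem}

\begin{document}
\title[Sums of four smooth squares]{Uniformity estimates on spheres and sums of four smooth squares}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that every sufficiently large integer $n$ is a sum of at most four squares of positive integers whose prime factors do not exceed $\exp(C\sqrt{\log n\log\log n})$, where $C$ is an absolute constant. This answers a question of A.~S\'ark\"ozy. A bound of this shape was known for almost all $n$, by work of G.~Harcos, while the best bound valid for all large $n$ was $n^{365/1184+\varepsilon}$, due to V.~Blomer, J.~Br\"udern, and R.~Dietmann. The proof rests on two estimates with polynomial bounds for the Gowers $U^3$ norm. One controls averages of arbitrary bounded sequences over the integer points of a sphere, and the other supplies a very uniform weight supported on smooth numbers.
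\end{abstract}

\subjclass[2020]{Primary: 11P05; Secondary: 11B30, 11N25, 11E25.}
\maketitle

\section{Main results}
This article is about solutions of Lagrange's equation
\begin{equation}\label{E:Lagrange}
x_1^2+x_2^2+x_3^2+x_4^2=n
\end{equation}
in integers that have only small prime factors. We first state our result on this equation, and then the two uniformity estimates from which it is derived.

\subsection{Sums of smooth squares}
A positive integer is \emph{$y$-smooth} if none of its prime factors exceeds $y$. The question whether all large integers are sums of four squares of smooth numbers goes back to A.~S\'ark\"ozy (see \cite{Har,BBD}). In its weakest form it asks whether one can take $y=n^\varepsilon$ for every fixed $\varepsilon>0$.

A.~Balog and S\'ark\"ozy \cite{BS} had shown that every large $n$ is a sum of three $y$-smooth numbers with $y$ of the form $\exp(C\sqrt{\log n\log\log n})$. G.~Harcos \cite{Har} proved that \eqref{E:Lagrange} is solvable with $y$ of the same form, and $C=20$, for almost every $n$. Much less is known for individual $n$, since four squares are too few for the classical circle method. To our knowledge, the strongest result is that of V.~Blomer, J.~Br\"udern, and R.~Dietmann \cite{BBD}, who handled all large $n$ with
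$$
y=n^{365/1184+\varepsilon}.
$$
They reached $y=n^\varepsilon$ when only two of the four variables are required to be smooth. We show that a bound of the shape obtained by Harcos holds without exceptions.

\begin{theorem}\label{T:main}
There exists an absolute constant $C$ such that every sufficiently large integer $n$ is a sum of at most four squares of $y$-smooth positive integers, where
$$
y=\exp\big(C\sqrt{\log n\log\log n}\,\big).
$$
If in addition $8\nmid n$, then \eqref{E:Lagrange} has at least $n^{1-o(1)}$ solutions in $y$-smooth positive integers.
\end{theorem}
The words ``at most'' cannot be omitted, because $2\cdot 4^s$ is not a sum of four positive squares. We have not tried to find a good value for $C$.

\subsection{Averages over spheres}
Our strategy shares its focus on general bounded sequences with the work of Q.~Chu and N.~Frantzikinakis \cite{CF} on ergodic averages of non-commuting transformations. They treat the orbits of the different transformations as unrelated bounded sequences, use cubic averages to control the whole expression by a Gowers norm of any one sequence, and only at the end bring in the origin of the sequences, through a decomposition into a structured and a uniform part. We do the same with the four coordinates of a solution of \eqref{E:Lagrange}. The estimate for general bounded sequences is the following (the norm is defined in Section~\ref{SS:norms}).

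\begin{theorem}\label{T:sphere}
There exist absolute constants $C,c>0$ with the following property. Let $n$ be sufficiently large, $8\nmid n$, and $N:=\lfloor\sqrt n\rfloor$. Then there is a probability measure $\mu_n$ on the solutions of \eqref{E:Lagrange} in $[N]^4$, giving mass at most $n^{-1+o(1)}$ to each solution, such that for all $f_1,\ldots,f_4\colon[N]\to\C$ bounded by $1$ we have
$$
\Big|\int\prod_{i=1}^4f_i(x_i)\,d\mu_n\Big|\ll(\log n)^C\min_{1\leq i\leq4}\norm{f_i}_{U^3[N]}^c+\exp\big(-(\log n)^{3/4}\big).
$$
\end{theorem}
The example $f_i(x)=e(\alpha x^2)$ shows that the $U^2$ norm would not do. The polynomial dependence on the norm is essential for us, because the smooth numbers in Theorem~\ref{T:main} are very sparse.

The measure $\mu_n$ favors solutions for which $x_1+\ii x_2$ and $x_3+\ii x_4$ have many Gaussian prime factors. Conjugating some of these factors produces other solutions, and comparing two such solutions leads to a system of four linear forms. The link between Gaussian factorization and Gowers norms has been exploited before, notably by Frantzikinakis and B.~Host \cite{FH} and by B.~Green and M.~Sawhney \cite{GS}. For other recent work on quaternary quadrics with arbitrary weights, see \cite{GSS}.

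\subsection{Uniform weights}
To apply Theorem~\ref{T:sphere} we need a weight supported on smooth numbers that is equal to $1$ plus a very uniform function. As is customary in this subject (compare \cite{BS,Har}), we use products of a short unrestricted variable and a long restricted one.

\begin{theorem}\label{T:weight}
There exists an absolute constant $c>0$ with the following property. Let $Y,N$ be integers with $2\leq Y\leq N^{1/20}$, and let $\cA$ be a non-empty set of integers in $(N/(2Y),N/Y]$, none of which has a prime factor $\leq 2Y$. Define
$$
B:=\frac{N}{Y|\cA|},\qquad w(x):=\E_{a\in\cA}\,a\one_{a\mid x}\quad(x\in[N]).
$$
Then $0\leq w\leq B$ and $\norm{w-1}_{U^3[N]}\ll BY^{-c}$.
\end{theorem}
Gowers uniformity of functions with multiplicative structure is usually proved by combining an inverse theorem with equidistribution on nilmanifolds; see \cite{FH}, and \cite{Lac} for $N^\varepsilon$-smooth numbers. Even the quasi-polynomial form of this theory (see \cite{Leng}) loses too much in our range. Instead, we stop the argument of T.~Gowers \cite{Gow} at the point where it produces a Freiman homomorphism, up to which all bounds are polynomial. A bilinear argument in the spirit of I.~K\'atai \cite{Kat} then shows that this homomorphism is constant on a large set.

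\subsection{Open problems related to smooth squares}
Two natural questions are not answered by our argument.
\begin{problem}
Does Theorem~\ref{T:main} hold with $y=\exp((\log n)^\varepsilon)$ for every $\varepsilon>0$?
\end{problem}
A weight supported on $y$-smooth numbers vanishes on the multiples of any prime in $(y,2y]$, so its distance from $1$ in the $U^3$ norm is at least a fixed negative power of $y$. For smaller $y$ one would therefore have to work with a non-constant structured part.
\begin{problem}
Let $\varepsilon>0$. Is every large $n\not\equiv0,4,7\pmod 8$ a sum of three squares of $n^\varepsilon$-smooth numbers?
\end{problem}
A result with a fixed exponent is given in \cite{BBD}. Our method uses two disjoint pairs of variables and does not apply.

\subsection{General conventions and notation}
We let $[N]:=\{1,\ldots,N\}$ and $e(t):=e^{2\pi\ii t}$, and we write $\norm{t}$ for the distance from $t$ to the nearest integer. Functions on $[N]$ are extended by $0$ to $\Z$, and $\Z[\ii]$ is identified with $\Z^2$. The symbol $\E$ denotes an average over a finite set, and $\cC$ denotes complex conjugation. For $\epsilon\in\{0,1\}^s$ we put $|\epsilon|:=\epsilon_1+\cdots+\epsilon_s$. The letters $C,c$ stand for positive absolute constants that may change from one occurrence to the next. The constants implied by $\ll$ and $O(\cdot)$ are absolute.

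\section{Background material}
This section contains the known results that enter the proofs.

\subsection{The $U^3$ norm and cubic averages}\label{SS:norms}
For $f\colon[N]\to\C$ we define
$$
\norm{f}_{U^3[N]}^8:=\frac1{N^4}\sum_{x\in\Z,\ m\in\Z^3}\ \prod_{\epsilon\in\{0,1\}^3}\cC^{|\epsilon|}f(x+\epsilon\cdot m).
$$
This norm is at most $\norm f_\infty$ and does not change when $f$ is multiplied by $e(\theta x)$. If the eight copies of $f$ are replaced by functions $f_\epsilon$, then the modulus of the resulting expression is at most $\prod_\epsilon\norm{f_\epsilon}_{U^3[N]}$; this is the Gowers-Cauchy-Schwarz inequality \cite[Lemma~3.8]{Gow}. We also use the following standard relative of it.

\begin{lemma}\label{L:cubic}
Let $s\in\{3,4\}$, $d_1,\ldots,d_s\in\Z[\ii]$, and $R\in\N$, with $R|d_j|\leq N$ for all $j$. Let $b_j\colon\Z[\ii]\to\C$ be bounded by $1$ and invariant under translation by $d_j$. Let $Z\colon\Z[\ii]\to\C$ be such that $G:=Zb_1\cdots b_s$ vanishes outside $[N]^2$. Then
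$$
\Big|\frac1{N^2}\sum_vG(v)\Big|^{2^s}\ll\E_{v\in[-5N,5N]^2}\ \E_{h^0,h^1\in[R]^s}\prod_{\epsilon\in\{0,1\}^s}\cC^{|\epsilon|}Z(v_\epsilon),
$$
where $v_\epsilon:=v+\sum_jh_j^{\epsilon_j}d_j$. The inner average is non-negative for every $v\in\Z[\ii]$.
\end{lemma}
\begin{proof}
We have $\sum_vG(v)=\sum_{v\in[-5N,5N]^2}\E_{h\in[R]^s}G(v+\sum_jh_jd_j)$. For fixed $v$, the factor coming from $b_j$ does not depend on $h_j$. One application of the Cauchy-Schwarz inequality for each $j$ bounds the $2^s$-th power of the modulus of the average over $h$ by the inner average in the statement, which is an average of squared moduli. H\"older's inequality in $v$ finishes the proof.
\end{proof}

By the Cauchy-Schwarz inequality, a set with at least $\eta D$ elements in an interval of length $D$ contains $\gg\eta^{2^s}D^{s+1}$ cubes $(j+\epsilon\cdot d)_{\epsilon\in\{0,1\}^s}$, for $s=2,3$. Discarding the cubes that have a short side, we see that if $D\geq C\eta^{-2^s}$, then the set contains a cube with
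\begin{equation}\label{E:cube}
c\,\eta^{2^s}D\leq d_1,\ldots,d_s\leq D.
\end{equation}

\subsection{Freiman homomorphisms}
A map $\phi$ from $H\subset\Z$ to an abelian group is a \emph{Freiman homomorphism of order $s$} if $\phi(h_1)+\cdots+\phi(h_s)$ depends only on $h_1+\cdots+h_s$.

\begin{theorem}[{\bf\cite{Gow}}]\label{T:Gowers}
Let $0<\delta\leq1/2$, and let $g\colon[N]\to\C$ be bounded by $1$ and satisfy $\norm g_{U^3[N]}\geq\delta$. Then there exist a prime $N'\in[10N,20N]$, a set $H\subset[-N,N]$ with $|H|\geq\delta^CN$, and a Freiman homomorphism $\phi\colon H\to(\frac1{N'}\Z)/\Z$ of order $4$, such that
$$
\Big|\sum_xg(x)\,\bar g(x+h)\,e(\phi(h)x)\Big|\geq\delta^CN\quad\text{for every }h\in H.
$$
\end{theorem}
Indeed, view $g$ as a function on $\Z/N'\Z$. By Parseval's identity, for $\gg\delta^8N$ values of $h$ there is a frequency $\phi(h)$ at which the displayed sum has modulus $\gg\delta^4N$. Proposition~6.1 and Corollary~7.6 of \cite{Gow} then give a subset of size $\geq\delta^CN$ on which $\phi$ is a Freiman homomorphism, even of order $8$.

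\subsection{Facts from number theory}
For $a_1,\ldots,a_4,n\in\N$, the singular series is $\mathfrak S:=\prod_p\sigma_p$, where
$$
\sigma_p:=\lim_{s\to\infty}p^{-3s}\,\#\{x\in(\Z/p^s\Z)^4\colon a_1x_1^2+\cdots+a_4x_4^2\equiv n\}.
$$

\begin{theorem}[{\bf\cite{Klo,BD,Wai}}]\label{T:Kloosterman}
If $\gcd(a_1,\ldots,a_4)=1$, then the number of $x\in\Z^4$ with $a_1x_1^2+\cdots+a_4x_4^2=n$ is
$$
\frac{\pi^2\,\mathfrak S\,n}{\sqrt{a_1a_2a_3a_4}}+O\big((a_1a_2a_3a_4)^C\,n^{1-c}\big).
$$
\end{theorem}
For fixed coefficients this is due to H.~Kloosterman \cite{Klo}. The polynomial dependence on the coefficients is a weak form of the uniform estimates in \cite{BD,Wai}; by Siegel's formula, the main term is the weighted average of the number of representations over the genus. By Jacobi's formula, \eqref{E:Lagrange} has at least $2n$ integer solutions when $8\nmid n$. Hence its singular series $\mathfrak S_0$ satisfies
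\begin{equation}\label{E:Jacobi}
\mathfrak S_0\gg1\quad\text{for all large $n$ with }8\nmid n.
\end{equation}

Let $r(m)$ be the number of $z\in\Z[\ii]$ with $|z|^2=m$, so that $r(m)=0$ unless $m$ is a non-negative integer. For $m\in\N$ it is at most four times the number of divisors of $m$, and P.~Shiu's theorem \cite{Shiu} gives
\begin{equation}\label{E:Shiu}
\sum_{1\leq m\leq X,\ m\equiv a\ (\mathrm{mod}\ q)}r(m)^3\ll\frac Xq(\log X)^7
\end{equation}
whenever $X\geq2$, $q\leq X^{1/2}$, and $\gcd(a,q)=1$.

Finally, the large sieve inequality shows that if $|b(a)|\leq1$, and the points $\theta_i$ are $1/M$-separated modulo $1$, then
\begin{equation}\label{E:LS}
\sum_i\Big|\sum_{1\leq a\leq M}b(a)e(\theta_ia)\Big|^2\ll M^2.
\end{equation}

\section{Uniformity estimates for averages over spheres}
In this section we prove Theorem~\ref{T:sphere}. We write
$$
F(v):=f_1(\Re v)f_2(\Im v),\qquad F'(v):=f_3(\Re v)f_4(\Im v)\qquad(v\in\Z[\ii]).
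$$
It is helpful to look first at a simplified argument. Let $q$ and $q'$ each be a product of $k$ primes congruent to $1$ modulo $4$. A solution of $q|z|^2+q'|z'|^2=n$ gives a solution $(\kappa z,\kappa'z')$ of \eqref{E:Lagrange} for every choice of Gaussian integers $\kappa,\kappa'$ with $|\kappa|^2=q$ and $|\kappa'|^2=q'$. Up to units there are $2^k$ choices of $\kappa$. If $f_1$ has small $U^3$ norm, then the corresponding functions $z\mapsto F(\kappa z)$ are almost orthogonal, and so their average has size about $2^{-k/2}$ for most $z$.

This argument gains a power of $2^k$ but requires the $U^3$ norm to be smaller than a power of $1/q$, and $q\geq k!$. To get polynomial bounds we conjugate only a few of the primes, and we average over the choice of the remaining ones.

\subsection{The measure}
Let $n$ be large, $8\nmid n$, and
$$
L:=\log n,\qquad k:=\lceil L^{9/10}\rceil,\qquad T:=k^{100}.
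$$
We use repeatedly that $T^k=n^{o(1)}$. There are $\gg T/\log T$ primes $p\equiv1\pmod4$ in $(T/2,T]$ that do not divide $n$. We fix disjoint sets $P_1,\ldots,P_{2k}$ of such primes, with $|P_i|\geq T/k^2$, and for each of these primes we fix a factorization $p=\varpi_p\overline{\varpi}_p$ in $\Z[\ii]$.

Independently for $i\in[2k]$, choose $p_i\in P_i$ uniformly at random, and then choose $\pi_i\in\{\varpi_{p_i},\overline\varpi_{p_i}\}$ uniformly at random. Put
$$
\kappa:=\pi_1\cdots\pi_k,\quad\kappa':=\pi_{k+1}\cdots\pi_{2k},\quad q:=|\kappa|^2,\quad q':=|\kappa'|^2.
$$
We define a measure $\lambda_n$ on the integer solutions of \eqref{E:Lagrange} by
$$
\int\Phi\,d\lambda_n:=\E\ \frac{qq'}n\sum_{\substack{z,z'\in\Z[\ii]\\ q|z|^2+q'|z'|^2=n}}\Phi(\kappa z,\kappa'z').
$$

\begin{lemma}\label{L:mass}
Every point has $\lambda_n$-mass at most $n^{-1+o(1)}$, and $\lambda_n([N]^4)\gg1$.
\end{lemma}
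\begin{proof}
The first claim holds because $qq'\leq T^{2k}$.

For the second, we apply Theorem~\ref{T:Kloosterman} to the coefficients $q,q,q',q'$. If $p\nmid qq'$, then multiplication by $\kappa$ and by $\kappa'$ is invertible modulo powers of $p$, so $\sigma_p$ is the same as for \eqref{E:Lagrange}. If $p\mid qq'$, then $p\equiv1\pmod4$ and $p\nmid n$, so $\sigma_p=1-p^{-1}$, whereas the corresponding factor of $\mathfrak S_0$ is $1-p^{-2}$. By \eqref{E:Jacobi} we get $\mathfrak S\geq(1-2/T)^{2k}\mathfrak S_0\gg1$. Thus the equation $q|z|^2+q'|z'|^2=n$ has $\gg n/(qq')$ solutions, and the total mass of $\lambda_n$ is $\gg1$.

At most $n^{1/2+o(1)}$ solutions of \eqref{E:Lagrange} have a zero coordinate, and their total mass is $o(1)$. Since we may multiply $z$ and $z'$ by units, exactly $1/16$ of the remaining mass lies in $[N]^4$.
\end{proof}
We let $\mu_n$ be the normalized restriction of $\lambda_n$ to $[N]^4$.

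\subsection{Correlations along a rotation}
Let $\gamma=a+b\ii$ satisfy $ab(a^2-b^2)\neq0$ and $Q:=|\gamma|^2\leq N$. For $v\in\gamma\Z[\ii]$ let $v^*:=\bar\gamma v/\gamma$. Given $g_1,\ldots,g_4\colon[N]\to\C$ bounded by $1$, and $Z\colon\Z[\ii]\to\C$, we define
$$
\Sigma_\gamma(Z):=\frac1{N^2}\sum_{v\in\gamma\Z[\ii]}Z(v)\,g_1(\Re v)\,g_2(\Im v)\,g_3(\Re v^*)\,g_4(\Im v^*).
$$
Let $b_1,\ldots,b_4$ be the last four factors, extended by $0$ outside $\gamma\Z[\ii]$. They are invariant under translation by
\begin{equation}\label{E:directions}
d_1:=\ii Q,\qquad d_2:=Q,\qquad d_3:=\ii\gamma^2,\qquad d_4:=\gamma^2
\end{equation}
respectively. All four directions have modulus $Q$, so Lemma~\ref{L:cubic} applies with $R:=\lfloor N/Q\rfloor$. We use it in two ways.

\begin{lemma}\label{L:vN}
For every character $Z$ of $\Z^2$ we have
$$
|\Sigma_\gamma(Z)|\ll Q\min\big(\norm{g_1}_{U^3[N]},\norm{g_2}_{U^3[N]}\big).
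$$
\end{lemma}
\begin{proof}
The character can be absorbed into $g_1$ and $g_2$ without changing their norms, so we may suppose that it is trivial. Apply Lemma~\ref{L:cubic} to the function $g_1(\Re v)$, eliminating $b_2,b_3,b_4$. The real parts of $d_2,d_3,d_4$ are the non-zero integers $e_1:=Q$, $e_2:=-2ab$, $e_3:=a^2-b^2$. Let $\nu_j$ be the distribution of $(h-h')e_j$, where $h,h'$ are independent and uniform in $[R]$. We get
$$
|\Sigma_\gamma(1)|^8\ll\frac1N\sum_{m\in\Z^3}\nu_1(m_1)\nu_2(m_2)\nu_3(m_3)\sum_{x\in\Z}\prod_{\epsilon\in\{0,1\}^3}\cC^{|\epsilon|}g_1(x+\epsilon\cdot m).
$$
The Fourier transform of $\nu_j$ is non-negative and has integral $\nu_j(0)=1/R$. We insert the Fourier expansions of the $\nu_j$, write $e(\theta m_j)=e(\theta(x+m_j))e(-\theta x)$, and use the Gowers-Cauchy-Schwarz inequality. This bounds the right hand side by $N^3R^{-3}\norm{g_1}^8_{U^3[N]}\ll Q^3\norm{g_1}^8_{U^3[N]}$.

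For $g_2$ the argument is the same, with the imaginary parts $Q$, $a^2-b^2$, $2ab$ of $d_1,d_3,d_4$.
\end{proof}

The second estimate deals with the divisibility conditions built into $\lambda_n$. For $p\in P_i$ and $v\in\Z[\ii]$ let
$$
X_p(v):=\begin{cases}
\frac p2\big(\one_{\varpi_p\mid v}+\one_{\overline\varpi_p\mid v}\big)-1&\text{if }i\leq k,\\[3pt]
\frac{p^2}{p-1}\,\one_{p\mid n-|v|^2}-1&\text{if }i>k.
\end{cases}
$$
The function $X_p$ depends only on $v$ modulo $p$ and takes values in $[-1,2T]$. It has mean zero; in the second case this is because $|v|^2\equiv n\pmod p$ has $p-1$ solutions. Furthermore, if $p\nmid|d|^2$, then $X_p$ differs from $-1$ at no more than two points of any line modulo $p$ with direction $d$. Therefore
\begin{equation}\label{E:line}
\E_{h\in\Z/p\Z}|X_p(v+hd)|\ll1\quad\text{for all }v,\text{ if }p\nmid|d|^2.
\end{equation}
For $i\in[2k]$ and $S\subset[2k]$ we put
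$$
Z_i:=\E_{p\in P_i}X_p,\qquad Z_S:=\prod_{i\in S}Z_i.
$$

\begin{lemma}\label{L:weights}
Suppose that $Q\leq T^k$ and that no prime in $\bigcup_{i\in S}P_i$ divides $Q$. Then
$$
|\Sigma_\gamma(Z_S)|\ll T^{-|S|/32}.
$$
\end{lemma}
\begin{proof}
Apply Lemma~\ref{L:cubic} with all four directions \eqref{E:directions}. It bounds $|\Sigma_\gamma(Z_S)|^{16}$ by a constant times the average, over all choices of primes $p_{i,\epsilon}\in P_i$, of
\begin{equation}\label{E:sixteen}
\E_v\,\E_{h^0,h^1}\prod_{i\in S}\ \prod_{\epsilon\in\{0,1\}^4}X_{p_{i,\epsilon}}(v_\epsilon).
\end{equation}
The product is bounded by $n^{o(1)}$ and has period $n^{o(1)}$ in each of its ten integer variables, and each variable runs over an interval of length at least $n^{1/2-o(1)}$. So with an error $O(n^{-1/3})$ we can average over complete residue systems. By the Chinese remainder theorem the complete average is a product over the primes that occur.

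Suppose that $p\in P_i$ occurs at exactly $m$ vertices $\epsilon$. If $m=1$, then its factor is $0$, since $X_p$ has mean zero. If $m\geq2$, choose two such vertices $\epsilon,\epsilon'$, and $j$ with $\epsilon_j\neq\epsilon'_j$. When all variables except $h_j^0,h_j^1$ are fixed, $v_\epsilon$ and $v_{\epsilon'}$ run independently over two lines with direction $d_j$. Since $p\nmid|d_j|^2=Q^2$, estimate \eqref{E:line} shows that the factor is $O(T^{m-2})$.

Hence a choice of the sixteen primes $(p_{i,\epsilon})_\epsilon$ that takes $s$ distinct values contributes $O(T^{16-2s})$. There are $O(T^s)$ such choices. The average over the choices made in $P_i$ is therefore
$$
\ll|P_i|^{-16}\sum_{s=1}^8T^{16-s}\ll k^{32}\,T^{-1},
$$
and so its modulus is at most $T^{-1/2}$ when $n$ is large. The sets $P_i$ are disjoint, so these averages multiply, and we get
$$
|\Sigma_\gamma(Z_S)|^{16}\ll T^{-|S|/2}+n^{-1/3}\ll T^{-|S|/2}.\qedhere
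$$
\end{proof}

Together, the two lemmas give the main estimate of this section.

\begin{proposition}\label{P:key}
Let $I\subset[k]$ be non-empty and let $\gamma:=\prod_{i\in I}\pi_i$, for any admissible choice of the $\pi_i$. Let $\delta:=\min(\norm{g_1}_{U^3[N]},\norm{g_2}_{U^3[N]})$. Then
$$
\Big|\Sigma_\gamma\Big(\prod_{i\in[2k]\setminus I}(1+Z_i)\Big)\Big|\ll T^{|I|}\,\delta^{1/200}.
$$
\end{proposition}
\begin{proof}
The number $Q=|\gamma|^2\leq T^{|I|}$ is odd, square-free, and greater than $1$, so $ab(a^2-b^2)\neq0$. We expand the product as the sum of $Z_S$ over $S\subset[2k]\setminus I$.

Each $X_p$ has $p^2$ Fourier coefficients, of modulus at most $\E|X_p|\leq2$. So $Z_S$ is a linear combination of characters whose coefficients have total modulus at most $T^{3|S|}$. Lemmas~\ref{L:vN} and~\ref{L:weights} give
$$
|\Sigma_\gamma(Z_S)|\ll\min\big(Q\,T^{3|S|}\delta,\ T^{-|S|/32}\big)\leq Q\,\delta^{1/200}\,T^{-|S|/100},
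$$
where we took the geometric mean with weights $1/200$ and $199/200$. Since $T^{1/100}=k$, the sum of $T^{-|S|/100}$ over all $S$ is at most $(1+1/k)^{2k}\ll1$.
\end{proof}

\subsection{Proof of Theorem~\ref{T:sphere}}
By Lemma~\ref{L:mass} it suffices to bound $\Lambda:=\int\prod_if_i(x_i)\,d\lambda_n$. The construction is symmetric in the two pairs of variables, so we only need a bound in terms of
$$
\delta:=\min\big(\norm{f_1}_{U^3[N]},\norm{f_2}_{U^3[N]}\big).
$$
We may assume that $\delta>0$. Write $\E_{\mathbf p}$ for the average over the primes $p_i$, and $\E_\kappa$ for the average over $\pi_1,\ldots,\pi_k$ when these primes are fixed.

First we eliminate $F'$. Since $|F'|\leq1$, we have
$$
|\Lambda|\leq\E_{\mathbf p}\,\frac{qq'}n\sum_zr\Big(\frac{n-q|z|^2}{q'}\Big)\,|\E_\kappa F(\kappa z)|.
$$
If $qm+q'm'=n$, then $m$ lies in a fixed reduced class modulo $q'$, and $m'$ in a fixed reduced class modulo $q$; in particular neither is zero. By H\"older's inequality and \eqref{E:Shiu},
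$$
\frac{qq'}n\sum_zr\Big(\frac{n-q|z|^2}{q'}\Big)^2=\frac{qq'}n\sum_{qm+q'm'=n}r(m)\,r(m')^2\ll L^7.
$$
The Cauchy-Schwarz inequality now gives
\begin{equation}\label{E:variance}
|\Lambda|^2\ll L^7\,V,\qquad V:=\E_{\mathbf p}\,\frac qn\sum_zW(z)\,|\E_\kappa F(\kappa z)|^2,
\end{equation}
where
$$
W(z):=\prod_{i>k}\big(1+X_{p_i}(\kappa z)\big)\geq q'\,\one_{q'\mid n-q|z|^2}.
$$
Note that $W$ depends on $\kappa$ only through $q$.

Next we estimate $V$. For $J\subset[k]$, let $\kappa^J$ be obtained from $\kappa$ by conjugating the factors $\pi_i$ with $i\in J$. Given the primes $p_i$, it has the same distribution as $\kappa$. Fix an integer $t$ with $0\leq t\leq k^{8/9}$, and let $J,J'$ range over the subsets of $[k]$ with $t$ elements. Then
$$
|\E_\kappa F(\kappa z)|^2\leq\E_\kappa\big|\E_JF(\kappa^Jz)\big|^2=\E_{J,J'}\,\E_\kappa F(\kappa z)\overline{F(\kappa^{J\triangle J'}z)}.
$$
Hence $V\leq\E_{J,J'}|V(J\triangle J')|$, where
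$$
V(I):=\E_{\mathbf p}\,\E_\kappa\,\frac qn\sum_zW(z)\,F(\kappa z)\overline{F(\kappa^Iz)}.
$$
Put $v:=\kappa z$ and $\gamma:=\prod_{i\in I}\pi_i$, so that $\kappa^Iz=\bar\gamma v/\gamma$. We have $q\one_{\kappa\mid v}=\prod_{i\leq k}p_i\one_{\pi_i\mid v}$. Averaging over the $\pi_i$ with $i\notin I$, we find
$$
V(I)=\E_\gamma\,\frac{|\gamma|^2}n\sum_{v\in\gamma\Z[\ii]}F(v)\overline{F(\bar\gamma v/\gamma)}\prod_{i\in[2k]\setminus I}(1+Z_i(v)).
$$
If $I=\emptyset$, then the product is an average of non-negative functions with mean $1$ and period $n^{o(1)}$, so $V(\emptyset)\ll1$. If $I\neq\emptyset$, then Proposition~\ref{P:key}, applied to $f_1,f_2,\bar f_1,\bar f_2$, gives $|V(I)|\ll T^{2|I|}\delta^{1/200}$. The probability that $J=J'$ is $\binom kt^{-1}\leq k^{-t/9}=T^{-t/900}$, and always $|J\triangle J'|\leq2t$. We conclude that
$$
V\ll T^{-t/900}+T^{4t}\delta^{1/200}.
$$

Finally, we take for $t$ the largest integer in $[0,k^{8/9}]$ with $T^t\leq\delta^{-1/1000}$. The second term is then at most $\delta^{1/1000}$. By maximality, either $T^{t+1}>\delta^{-1/1000}$, and the first term is at most $T\delta^c$, or $t+1>k^{8/9}\geq L^{4/5}$, and the first term is $\ll\exp(-L^{4/5})$. Since $T\leq L^{100}$, the theorem follows from \eqref{E:variance}. \qed

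\section{Uniform weights and sums of smooth squares}
In this section we prove Theorems~\ref{T:weight} and~\ref{T:main}. In the notation of Theorem~\ref{T:weight}, let $M:=N/Y$ and $\beta(a):=\frac aM\one_\cA(a)$, so that $0\leq\beta\leq1$. If $x=aj\leq N$ with $a\in\cA$, then $j<2Y$, and so $j$ is the largest $2Y$-smooth divisor of $x$. Thus $x$ has at most one divisor in $\cA$, which gives $0\leq w\leq B$. The function
\begin{equation}\label{E:g}
g(x):=\frac{w(x)-1}B=\sum_a\beta(a)\Big(\one_{a\mid x}-\frac1a\Big)\qquad(x\in[N])
\end{equation}
is therefore bounded by $1$, and we have to show that $\norm g_{U^3[N]}\ll Y^{-c}$.

\subsection{The linear case}
\begin{lemma}\label{L:linear}
For every interval $I\subset[N]$ and every $\theta\in\R$ we have
$$
\Big|\sum_{x\in I}g(x)e(\theta x)\Big|\ll NY^{-1/4}.
$$
\end{lemma}
\begin{proof}
Suppose first that $\norm\theta\leq Y^{1/2}/N$. For each $a$, split $I$ into blocks of length $a$ and a shorter remainder. The sum of $(\one_{a\mid x}-1/a)e(\theta x)$ is $O(a\norm\theta)$ over a block and $O(1)$ over the remainder, hence $O(Y^{1/2})$ over $I$. Summing over $a\leq M$ gives $O(NY^{-1/2})$.

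Now suppose that $\norm\theta>Y^{1/2}/N$. The terms $1/a$ in \eqref{E:g} contribute $O(\norm\theta^{-1})=O(NY^{-1/2})$. The other terms contribute
$$
\ll\sum_{a\in\cA}\min\big(Y,\norm{\theta a}^{-1}\big)\leq MY^{3/4}+Y|\cA'|,
$$
where $\cA':=\{a\in\cA\colon\norm{\theta a}\leq Y^{-3/4}\}$. It remains to show that $|\cA'|\ll MY^{-1/4}$. By Dirichlet's theorem, $\theta=b/r+\lambda$ with $\gcd(b,r)=1$, $r\leq2M$, and $|\lambda|\leq1/(2rM)$.

If $r=1$, then $\norm{\theta a}=a\norm\theta$ for $a\leq M$, so $|\cA'|\leq Y^{-3/4}/\norm\theta\leq MY^{-1/4}$.

If $r>1$, then $\norm{\theta a}\geq\frac12\norm{ba/r}$ for $a\leq M$, so $\norm{ba/r}\leq2Y^{-3/4}$ for $a\in\cA'$. When $r<Y^{3/4}/2$ this forces $r\mid a$, which is impossible for $a\in\cA$. When $r\geq Y^{3/4}/2$ it gives $|\cA'|\ll(M/r+1)(rY^{-3/4}+1)\ll MY^{-3/4}$.
\end{proof}

\subsection{A rigidity property of Freiman homomorphisms}
The next lemma says that a function cannot be additive and behave like $\theta/j$ at the same time, except in a trivial way.

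\begin{lemma}\label{L:rigid}
There exists an absolute constant $C$ with the following property. Let $0<\eta\leq1/2$, $Y\geq\eta^{-C}$, and $0<\varepsilon\leq Y^{-10}$. Let $\cJ\subset[2Y]$ satisfy $|\cJ|\geq\eta Y$, and let $u\colon\cJ\to\R/\Z$ be a Freiman homomorphism of order $2$ such that, for some $\theta$,
$$
\norm{ju(j)-\theta}\leq\varepsilon\quad\text{for every }j\in\cJ.
$$
Then there is a positive integer $r\leq\eta^{-C}$ such that $\norm{ru(j)}\leq\eta^{-C}\varepsilon/Y$ for at least $\eta^CY$ elements $j\in\cJ$.
\end{lemma}
\begin{proof}
Let $D:=\lceil\eta^{-C_1}\rceil$, where $C_1$ is a large absolute constant and $C$ is large in terms of $C_1$. Call $j\in\cJ$ \emph{good} if $\norm{ru(j)}\leq Y^3\varepsilon$ for some positive integer $r\leq2D^3$.

We claim that at least $\eta Y/2$ elements are good. Otherwise, some interval of length $D$ contains at least $\eta D/6$ elements of $\cJ$ that are not good. By \eqref{E:cube} these contain a cube $(j+\epsilon\cdot d)_{\epsilon\in\{0,1\}^3}$ with $d_1,d_2,d_3\in[D]$. Since $u$ is a Freiman homomorphism, there are $\xi_1,\xi_2,\xi_3\in\R/\Z$ with $u(j+\epsilon\cdot d)=u(j)+\epsilon\cdot\xi$. Taking first and second differences in $\epsilon$ of $(j+\epsilon\cdot d)(u(j)+\epsilon\cdot\xi)$, we get
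\begin{equation}\label{E:differences}
\norm{d_3u(j)+(j+d_3)\xi_3}\leq2\varepsilon,\qquad\norm{d_s\xi_t+d_t\xi_s}\leq4\varepsilon\quad(s\neq t).
\end{equation}
The identity
$$
2d_1d_2\xi_3=d_1(d_2\xi_3+d_3\xi_2)+d_2(d_1\xi_3+d_3\xi_1)-d_3(d_1\xi_2+d_2\xi_1)
$$
then gives $\norm{2d_1d_2\xi_3}\leq12D\varepsilon$. Multiplying the first relation in \eqref{E:differences} by $2d_1d_2$, we find that $\norm{2d_1d_2d_3u(j)}\ll(D^2+YD)\varepsilon\ll Y^2\varepsilon$. So $j$ is good, a contradiction. This proves the claim.

By the pigeonhole principle, the same $r$ works for at least $\eta Y/(4D^3)$ good elements. Discarding the smaller half of them, we obtain a set $\cJ'\subset\cJ\cap[\eta'Y,2Y]$ with $|\cJ'|\geq\eta'Y$, where $\eta'=\eta^{O(1)}$. For $j\in\cJ'$ let $\lambda(j)$ be the real number with $\lambda(j)\equiv ru(j)\pmod1$ and $|\lambda(j)|\leq Y^{-7}$. These numbers are so small that $\lambda\colon\cJ'\to\R$ is a Freiman homomorphism of order $2$, and that the real numbers $j\lambda(j)$ differ from each other by at most $2r\varepsilon$. Hence there is $\lambda_0\in\R$ such that
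\begin{equation}\label{E:hyperbola}
\lambda(j)=\frac{\lambda_0}j+O\Big(\frac{r\varepsilon}{\eta'Y}\Big)\quad\text{for every }j\in\cJ'.
\end{equation}
By \eqref{E:cube}, $\cJ'$ contains $j,\ j+d_1,\ j+d_2,\ j+d_1+d_2$ for some $d_1,d_2\geq\eta^{O(1)}Y$. The alternating sum of $\lambda$ over these four points is $0$, while the alternating sum of their reciprocals is
$$
\int_0^{d_1}\!\!\int_0^{d_2}\frac{2\,ds\,dt}{(j+s+t)^3}\geq\frac{2d_1d_2}{(2Y)^3}\geq\frac{\eta^{O(1)}}Y.
$$
It follows from \eqref{E:hyperbola} that $|\lambda_0|\leq\eta^{-O(1)}\varepsilon$, and then that $|\lambda(j)|\leq\eta^{-O(1)}\varepsilon/Y$ for every $j\in\cJ'$.
\end{proof}

\subsection{Proof of Theorem~\ref{T:weight}}
Let $\delta:=Y^{-c_0}$, where $c_0$ is a small absolute constant. We may assume that $Y$ is large in terms of $c_0$, so that $\delta\leq1/2$ and $\log Y\leq1/\delta$. In this proof $U\gtrsim U'$, or $U'\lesssim U$, means that $U\geq\delta^CU'$ for some absolute constant $C$ that does not depend on $c_0$. We suppose that $\norm g_{U^3[N]}\geq\delta$ and derive a contradiction.

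Let $N'$, $H$, $\phi$ be given by Theorem~\ref{T:Gowers}. Our aim is to show that $\phi$ is constant on a large set. For $d\in H-H$ we define
$$
\nu(d):=\#\{h\in H\colon h+d\in H\},\qquad\psi(d):=\phi(h)-\phi(h+d),
$$
where $h$ is any element counted by $\nu(d)$. Since $\phi$ has order $4$, the map $\psi$ is well defined and is a Freiman homomorphism of order $2$.

\subsubsection*{Using the bilinear structure}
In the sum of Theorem~\ref{T:Gowers} we replace the factor $g(x)$ by the expression \eqref{E:g}. By Lemma~\ref{L:linear}, the terms $1/a$ contribute $O(NY^{-1/4})$, which is negligible if $c_0$ is small. In the other terms we write $x=aj$. With $\beta_j(a):=\beta(a)\one_{a\leq N/j}$, we get
$$
\sum_{j<2Y}\sum_{h\in H}\Big|\sum_a\beta_j(a)\,\bar g(aj+h)\,e(\phi(h)aj)\Big|\gtrsim N^2.
$$
For suitable numbers $\omega(j,h)$ of modulus $1$, the left hand side equals
$$
\sum_{j<2Y}\sum_{x\in[N]}\bar g(x)\sum_{a\colon x-aj\in H}\beta_j(a)\,\omega(j,x-aj)\,e(\phi(x-aj)aj).
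$$
We apply the Cauchy-Schwarz inequality in $(j,x)$, extend the sum over $x$ to $\Z$, and expand the square. Call the two inner variables $a$ and $a-l$, and replace $x$ by $h:=x-aj$. The two arguments of $\phi$ are then $h$ and $h+jl$, and the factors $\omega$ no longer depend on $a$. We obtain
$$
\sum_{\substack{j<2Y,\ |l|\leq M\\ jl\in H-H}}\nu(jl)\,\Big|\sum_a\beta_j(a)\beta_j(a-l)\,e\big(aj\psi(jl)\big)\Big|\gtrsim\frac{N^3}Y=YM\cdot N\cdot M.
$$
Since $\nu\ll N$ and the inner sums have modulus at most $M$, there is a set $\mathcal D$ of $\gtrsim YM$ pairs $(j,l)$ for which
\begin{equation}\label{E:popular}
\nu(jl)\gtrsim N\quad\text{and}\quad\Big|\sum_a\beta_j(a)\beta_j(a-l)\,e\big(aj\psi(jl)\big)\Big|\gtrsim M.
\end{equation}

\subsubsection*{Applying the rigidity lemma}
Fix $l$. The sum in \eqref{E:popular} has the form $\sum_{a\leq X}\beta(a)\beta(a-l)e(a\theta)$, with $\theta=j\psi(jl)$ and $X$ depending on $j$. At the cost of halving the lower bound, we can round $X$ to one of $\lesssim1$ values. For each of these values, \eqref{E:LS} shows that the frequencies $\theta$ satisfying the lower bound are covered by $\lesssim1$ arcs of radius $1/M$.

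By the pigeonhole principle, for $\gtrsim M$ values of $l$ there are $\theta_l$ and a set $\cJ_l$ of $\gtrsim Y$ integers $j$ with $(j,l)\in\mathcal D$, such that
$$
\norm{j\psi(jl)-\theta_l}\leq1/M\quad\text{for every }j\in\cJ_l.
$$
The map $j\mapsto\psi(jl)$ is a Freiman homomorphism of order $2$ on $\cJ_l$, and $1/M\leq Y^{-10}$. If $c_0$ is small, Lemma~\ref{L:rigid} applies. It shows that for $\gtrsim YM=N$ pairs $(j,l)\in\mathcal D$ there is a positive integer $r\lesssim1$ with $\norm{r\psi(jl)}\lesssim1/N$. Only $\lesssim1$ elements of $(\frac1{N'}\Z)/\Z$ have this property. So $\psi(jl)$ takes one and the same value $\xi_0$ for $\gtrsim N$ pairs $(j,l)\in\mathcal D$. We may discard the fewer than $2Y$ pairs with $l=0$.

\subsubsection*{End of the proof}
The number of solutions of $jl=j'l'$ with $j,j'\in[2Y]$ and $1\leq|l|,|l'|\leq M$ is
$$
\ll M\sum_{j\leq j'\leq2Y}\frac{\gcd(j,j')}{j'}\ll MY\log Y\lesssim N.
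$$
By the Cauchy-Schwarz inequality, our pairs give $\gtrsim N$ distinct products $d=jl$. Each has $\psi(d)=\xi_0$ and $\nu(d)\gtrsim N$. Thus $\phi(h)-\phi(h')=\xi_0$ for $\gtrsim N^2$ pairs $(h,h')\in H^2$. Fixing a suitable $h'$, we see that $\phi$ takes a single value $\xi$ on $\gtrsim N$ elements of $H$.

Let $\widehat g(\theta):=\sum_xg(x)e(\theta x)$. By Theorem~\ref{T:Gowers}, Parseval's identity, and Lemma~\ref{L:linear},
$$
N^3\lesssim\sum_h\Big|\sum_xg(x)\bar g(x+h)e(\xi x)\Big|^2=\int_0^1|\widehat g(\theta+\xi)|^2\,|\widehat g(\theta)|^2\,d\theta\ll N^3Y^{-1/2}.
$$
This is false when $c_0$ is small enough and $Y$ is large. \qed

\subsection{Proof of Theorem~\ref{T:main}}
Suppose first that $8\nmid n$. Let $N:=\lfloor\sqrt n\rfloor$, $L:=\log n$, and
$$
Y:=\big\lceil\exp\big(K\sqrt{L\log L}\,\big)\big\rceil,\qquad M:=N/Y,
$$
where $K\geq2$ is an absolute constant chosen below and $n$ is large in terms of $K$. Put
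$$
u:=\Big\lfloor\frac{\log M}{2\log Y}\Big\rfloor,\qquad X:=M^{1/u}.
$$
Then $Y^2\leq X\leq Y^3$ and $u\leq K^{-1}\sqrt{L/\log L}\leq\log X$. By the prime number theorem with its classical error term, the interval $(2^{-1/u}X,X]$ contains $\gg X/(u\log X)\geq X/L$ primes, and all of them exceed $2Y$.

Let $\cA$ be the set of products of $u$ primes from this interval. Then $\cA\subset(M/2,M]$ and $|\cA|\geq(cX/L)^u/u!\geq ML^{-2u}$. So Theorem~\ref{T:weight} applies, with
$$
B\leq L^{2u}\leq\exp\big(\sqrt{L\log L}\,\big).
$$
The resulting weight $w$ is supported on integers $aj$ with $a\in\cA$ and $j<2Y$, and all of these are $Y^3$-smooth.

We write $\prod_{i=1}^4w(x_i)-1$ as a telescoping sum of four products. In each of them one factor is $w-1$, and all factors are bounded by $B$. Dividing the factors by $B$ and applying Theorems~\ref{T:sphere} and~\ref{T:weight}, we get
$$
\Big|\int\prod_{i=1}^4w(x_i)\,d\mu_n-1\Big|\ll B^4\big(L^CY^{-c}+\exp(-L^{3/4})\big).
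$$
The constants here do not depend on $K$. We fix $K>4/c$; then the right hand side tends to $0$. So for large $n$ the integral is at least $1/2$. Each solution contributes at most $B^4n^{-1+o(1)}=n^{-1+o(1)}$ to it. Hence \eqref{E:Lagrange} has at least $n^{1-o(1)}$ solutions in $Y^3$-smooth positive integers, and this proves the theorem for $8\nmid n$, with $C=4K$.

For general $n$, write $n=4^sm$ with $8\nmid m$. If $m$ is large enough for the preceding argument, we multiply the representation of $m$ that it provides by $4^s$. Otherwise $m$ is bounded, and we do the same with any representation of $m$ given by Lagrange's theorem. This completes the proof. \qed

\end{document}
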